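\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}

\title{Min-Oo's conjecture holds for small balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a metric with scalar curvature at least $n(n-1)$ on a small ball in the unit $n$-sphere is round if it has the same boundary metric as the round ball and no smaller boundary mean curvature. The corresponding statement for the hemisphere, conjectured by M.~Min-Oo, was disproved by S.~Brendle, F.~Marques, and A.~Neves. For smaller balls, it was proved by S.~Brendle and F.~Marques for metrics close to the round one.
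\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact, connected spin manifold with non-negative scalar curvature whose boundary has the metric and the mean curvature of the boundary of a Euclidean ball. P.~Miao \cite{Miao} and Y.~Shi and L.-F.~Tam \cite{ST} deduce from the positive mass theorem that $(M,g)$ is that ball. M.~Min-Oo conjectured that the hemisphere of the unit sphere $(\Sp^n,\bar g)$ is rigid in the same sense among manifolds with scalar curvature $R\geq n(n-1)$. S.~Brendle, F.~Marques, and A.~Neves \cite{BMN} give counterexamples for all $n\geq3$. On the other hand, S.~Brendle and F.~Marques \cite{BM} prove that a geodesic ball of radius $\delta$ with $\cos\delta\geq2/\sqrt{n+3}$ is rigid among metrics that are \emph{$C^2$-close to $\bar g$}. To our knowledge, it has remained open in every dimension $n\geq3$ whether there is any ball for which this closeness assumption can be dropped. We show that there is. Mean curvatures $H$ are computed with respect to the outward normal.

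\begin{theorem}\label{thm:main}
Let $\Omega\subset\Sp^3$ be a compact domain with smooth, connected boundary that lies in an open geodesic ball of radius $1/3$. Let $(M,g)$ be a compact, connected Riemannian $3$-manifold with $R\geq6$. Assume that there is an isometry $\partial M\to\partial\Omega$ under which $H_g\geq H_{\bar g}$. Then $(M,g)$ is isometric to $(\Omega,\bar g)$.
\end{theorem}

\begin{theorem}\label{thm:spin}
For every $n\geq3$ there is $\delta(n)>0$ with the following property. Let $\Omega\subset\Sp^n$ be a compact domain with smooth, connected, simply connected boundary that lies in an open geodesic ball of radius $\delta(n)$. Let $(M,g)$ be a compact, connected Riemannian spin $n$-manifold with $R\geq n(n-1)$. Assume that there is an isometry $\partial M\to\partial\Omega$ under which $H_g\geq H_{\bar g}$. Then $(M,g)$ is isometric to $(\Omega,\bar g)$.
\end{theorem}

In particular, a metric on $\Sp^n$ with $R\geq n(n-1)$ that agrees with $\bar g$ outside a ball of radius less than $\delta(n)$ is round. This is the spherical counterpart of the rigidity of $\R^n$ under compactly supported perturbations.

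G.~Cox, P.~Miao, and L.-F.~Tam \cite{CMT} extend the result of \cite{BM} to larger balls, again for metrics near $\bar g$. The global results we know of need further geometric hypotheses. M.~Llarull \cite{Llarull} assumes that $g\geq\bar g$. F.~Hang and X.~Wang assume that $g$ is conformal to $\bar g$ \cite{HW1} or that $\Ric\geq(n-1)g$ \cite{HW2}. In dimension $3$, M.~Eichmair \cite{Eichmair} imposes an isoperimetric condition, and F.~Marques and A.~Neves \cite{MN} a condition on the width.

Our starting point is the idea behind the splitting theorem of O.~Chodosh, M.~Eichmair, and V.~Moraru \cite{CEM}, which goes back to M.~Anderson and L.~Rodr\'iguez \cite{AR} and G.~Liu \cite{Liu}; see also \cite{CCE}. One shrinks the metric near a model surface in a way that raises the scalar curvature. The gain in area forces a minimizer into the region where the curvature inequality is strict, and the second variation forbids it to be there.

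Three difficulties arise in the sphere. First, great spheres are unstable. We therefore minimize area in the ball of radius $\pi/4$ subject to a \emph{non-linear} penalty on the area enclosed on the boundary, and we slide the penalty until the minimum is zero. This is related to the use of the isoperimetric profile by H.~Bray \cite{Bray}. Second, the constant test function is not sharp. We use the test functions of J.~Hersch \cite{Hersch} instead, as D.~Christodoulou and S.-T.~Yau \cite{CY} do for closed surfaces. Third, as in \cite{CEM}, a minimizer of the wrong topological type gives no contradiction. The round shell between the radii $1/3$ and $\pi/4$ allows us to prove that the minimizer is a single disk.

The proof of Theorem \ref{thm:spin} begins with the same deformation of the metric. There, harmonic spinors take the place of minimal surfaces as the source of area bounds.

The existence and regularity of the minimizers are established in Appendix \ref{sec:reg}.

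\section{Tools}

We smooth corners using the following consequence of \cite[Theorem 5]{BMN}.

\begin{lemma}\label{lem:corner}
Let two Riemannian $n$-manifolds be glued isometrically along a compact boundary component $S$. Assume that $R>n(n-1)$ near $S$ on both sides and that the sum of the two mean curvatures of $S$ is positive. The metric can be changed in an arbitrarily small neighborhood of $S$ so that it becomes smooth and has $R>n(n-1)$ there.
\end{lemma}

The next statement is part of \cite[Lemma 4.1]{HI}. It involves no curvature assumption.

\begin{lemma}\label{lem:exterior}
In a complete, one-ended, asymptotically flat $3$-manifold, remove the closure of the union of all closed immersed minimal surfaces. The metric completion of the unbounded component is diffeomorphic to $\R^3$ minus finitely many open balls with disjoint closures, and its boundary is minimal.
\end{lemma}

We need the variation formulae of A.~Ros and R.~Souam \cite{RS}, rearranged by the Gauss equation as in the work of C.~Li \cite{Li}.

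\begin{lemma}\label{lem:variation}
Let $E$ be a region in a compact Riemannian $3$-manifold with boundary $\Gamma$. Assume that its relative boundary $\Sigma$ is a smooth surface transverse to $\Gamma$, and let $a(E)=\area(E\cap\Gamma)$. Suppose that $E$ is stationary for $\area(\Sigma)+\lambda a(E)$, where $|\lambda|<1$. Then $\Sigma$ is minimal and meets $\Gamma$ at a constant angle with sine $s=\sqrt{1-\lambda^2}$. Every $\phi\in C^\infty(\Sigma)$ is the normal speed of a flow that preserves $\Gamma$. Along such a flow, $a'=s^{-1}\int_{\partial\Sigma}\phi$ and $(\area+\lambda a)''=Q(\phi)$, where
\[
Q(\phi)=\int_\Sigma|\nabla\phi|^2+\Big(K-\frac{R+|A|^2}{2}\Big)\phi^2+\int_{\partial\Sigma}\Big(k_g-\frac{H_\Gamma}{s}\Big)\phi^2.
\]
Here $K$, $A$, and $k_g$ are the Gauss curvature, second fundamental form, and boundary geodesic curvature of $\Sigma$.
\end{lemma}

The balancing argument of R.~Weinstock \cite{Weinstock}, followed by inverse stereographic projection, gives our test functions.

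\begin{lemma}\label{lem:hersch}
Let $\Sigma$ be a compact Riemannian disk and let $c\in(0,1)$. There is a conformal diffeomorphism $\Phi:\Sigma\to\{x\in\Sp^2:x_3\geq c\}$ with $\int_{\partial\Sigma}\Phi_1=\int_{\partial\Sigma}\Phi_2=0$. Its energy is $\int_\Sigma|\nabla\Phi|^2=4\pi(1-c)$.
\end{lemma}

Our last tool reduces both theorems to a non-existence statement. Fix $o\in\Sp^n$ and let $r$ be the distance from $o$. A \emph{strict filling of radius} $\delta\in(0,\pi/2)$ is a closed, connected Riemannian manifold $(N,g)$ that contains $\{r>\delta_1\}\subset\Sp^n$ as an open subset, for some $\delta_1<\delta$, and has the following properties:
\begin{enumerate}[(i)]
\item $g=e^{2\varphi(r)}\bar g$ on $\{r>\delta_1\}$, where $\varphi=0$ on $[\delta,\pi]$;
\item $\varphi<0$ and $\varphi'>0$ on $(\delta_1,\delta)$;
\item $R>n(n-1)$ on $N\setminus\{r\geq\delta\}$.
\end{enumerate}
The proof below uses the duality between scalar curvature deformations and static potentials, cf.~\cite{Corvino,MT}, and an integral identity for static metrics, cf.~\cite{Shen}.

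\begin{lemma}\label{lem:reduction}
Let $\Omega\subset\{r<\delta\}$ be a compact domain with smooth, connected boundary. Let $(M,g)$ be compact and connected with $R\geq n(n-1)$, and assume that $\partial M$ is isometric to $\partial\Omega$ with $H_g\geq H_{\bar g}$. If $M\cup(\Sp^n\setminus\Omega)$ carries no metric that makes it a strict filling of radius $\delta$, then $(M,g)$ is isometric to $(\Omega,\bar g)$.
\end{lemma}

\begin{proof}
Let $\psi=\exp(-1/(\delta-r))$ for $r<\delta$ and $\psi=0$ for $r\geq\delta$. Choose $\delta_1<\delta$ so that $\Omega\subset\{r<\delta_1\}$ and $\Delta\psi>0$ on $\{\delta_1\leq r<\delta\}$. For small $\epsilon>0$, the metric $(1-\epsilon\psi)^{4/(n-2)}\bar g$ satisfies (i) and (ii) and has $R>n(n-1)$ on this shell.

Let $M_1=M$ and $M_2=\{r\leq\delta_1\}\setminus\operatorname{int}\Omega$, with the metrics $g$ and $\bar g$. Both pieces are connected. Let $S=\partial\Omega$ and $S'=\{r=\delta_1\}$. To a pair of metrics on $M_1$ and $M_2$ we assign the function $\mathcal F$ on $M_1\sqcup M_2\sqcup S\sqcup S'$ that equals $R-n(n-1)$ on $M_1$ and $M_2$, the sum $H_1+H_2$ of the two mean curvatures on $S$, and $H_2-H_{\bar g}$ on $S'$. For the given pair, $\mathcal F\geq0$. Consider the linear space of functions
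\[
\sigma\mathcal F+\mathcal F'(h_1,h_2),
\]
where $\sigma\in\R$, the prime denotes linearization, and the $h_i$ are smooth symmetric tensors on $M_i$ whose tangential parts satisfy $h_1^\top=h_2^\top$ on $S$ and $h_2^\top=0$ on $S'$.

Suppose that this space contains a positive function. Then $\mathcal F>0$ for the pair $(g+th_1,\bar g+th_2)$ when $t>0$ is small. Scale this pair by $(1-\epsilon\psi(\delta_1))^{4/(n-2)}$ and attach the metric of the first paragraph along $S'$. For small $\epsilon$, Lemma \ref{lem:corner} applies at $S$ and $S'$ and yields a strict filling, contrary to assumption.

By the Hahn--Banach theorem, the space is therefore annihilated by a non-zero, non-negative measure. We identify this measure in steps. Tensors supported in the interior of $M_i$, together with elliptic regularity, show that it has a smooth density $V_i\geq0$ there with
\begin{equation}\label{eq:static}
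\nabla^2V_i=V_i\Big(\Ric-\frac{R}{n-1}\,g\Big).
\end{equation}
Along curves, this is a linear system of ordinary differential equations for $(V_i,dV_i)$. Thus $V_i$ is smooth up to the boundary, and it vanishes identically if $(V_i,dV_i)$ vanishes at one point. Let $\gamma$, $\nu_i$, and $A_i$ be the metric, outward normal, and second fundamental form of $\partial M_i$. Integration by parts gives
\[
\int_{M_i}V_i\,R'(h)+2\int_{\partial M_i}V_i\,H'(h)=\int_{\partial M_i}\big\langle h^\top,(\partial_{\nu_i}V_i)\gamma-V_iA_i\big\rangle;
\]
cf.~\cite{MT}. Let $d$ be the distance to $\partial M_i$ and let $\phi$ be supported near $\partial M_i$. The choice $h_i=d^2\phi g$ shows that the part of the measure on $M_i$ does not charge $\partial M_i$. The choice $h_i=d\,\phi g$ then shows that its density is $2V_1=2V_2$ on $S$ and $2V_2$ on $S'$. The term $\sigma\mathcal F$ and general $h_i$ now give
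\[
V_1\big(R-n(n-1)\big)=0,\qquad V_1(H_1+H_2)=0,\qquad(\partial_{\nu_1}V_1+\partial_{\nu_2}V_2)\gamma=V_1(A_1+A_2).
\]
Taking the trace, we obtain $\partial_{\nu_1}V_1+\partial_{\nu_2}V_2=0$ on $S$. Since $V_i\geq0$, every zero of $V_1$ in $M$ is a critical point. A zero would thus force $V_1$, then $V_2$, and then the whole measure to vanish. Hence $V_1>0$.

It follows that $R=n(n-1)$ and that $\partial M$ and $\partial\Omega$ have the same second fundamental form. By the Gauss and Codazzi equations, the trace-free, divergence-free tensor $\mathcal E=\Ric-(n-1)g$ satisfies $\mathcal E(\nu_1,\cdot)=0$ on $\partial M$. By \eqref{eq:static},
\[
\int_MV_1|\mathcal E|^2=\int_M\langle\nabla^2V_1,\mathcal E\rangle=\int_{\partial M}\mathcal E(\nabla V_1,\nu_1)=0.
\]
The glued metric on $M\cup(\Sp^n\setminus\Omega)$ is therefore $C^{1,1}$ and Einstein. Such a metric is analytic in harmonic coordinates \cite{DK}, so it has constant curvature $1$. Its volume exceeds half that of $\Sp^n$, so it is the round sphere. The embedding of the connected set $\Sp^n\setminus\Omega$ into this sphere is the restriction of an isometry, and the lemma follows.
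\end{proof}

\section{Proof of Theorem \ref{thm:main}}

By Lemma \ref{lem:reduction}, it suffices to derive a contradiction from a strict filling $(N,g)$ of dimension $3$ and radius $1/3$.

We first simplify the topology. Replace $\{r>\pi/4\}$ by a rotationally symmetric, asymptotically flat end that is foliated by strictly mean-convex spheres. By (ii) and the maximum principle, no closed minimal surface meets $\{r>\delta_1\}$. Pass to the region given by Lemma \ref{lem:exterior} and remove the end again. The inner boundary spheres lie where $R>6$. A small conformal change near them makes them strictly mean-convex and preserves (i)--(iii), with a larger $\delta_1$. Fill these spheres with balls, which we call \emph{plugs}, and extend the metric smoothly across the plugs. The result is a compact, simply connected manifold $\hat N$. Its boundary $\Gamma=\{r=\pi/4\}$ is a round sphere of area $2\pi$ and mean curvature $2$.

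A set $E\subset\hat N$ of finite perimeter is \emph{admissible} if each plug is contained in $E$ or disjoint from $E$. Let $P(E)$ be its perimeter in the interior of $\hat N$ and let $a(E)$ be the area of its trace on $\Gamma$. For $\mu\in[1/2,1]$ and $|t|\leq1/2$, let $X_\mu(t)=\sqrt{\mu+t^2/\mu}$. We define
\[
t(E)=\frac{a(E)}{2\pi}-\frac12,\qquad J_\mu(E)=\frac{P(E)}{2\pi}+X_\mu(t(E))-1.
\]
The function $X_\mu$ is even and convex in $t$ and increasing in $\mu$, with
\begin{equation}\label{eq:X}
X_\mu'=\frac{t}{\mu X_\mu},\qquad(X_\mu')^2=\frac1\mu-\frac1{X_\mu^2},\qquad X_\mu''=\frac1{X_\mu^3}.
\end{equation}
Define $\rho(E)\in[0,\pi/4]$ by $\cos\rho(E)=X_{1/2}(t(E))$. A circle in $\Gamma$ that encloses area $a(E)$ has length $2\pi\sin\rho(E)$. It spans a totally geodesic disk in $\Sp^3$ of area $2\pi(1-\cos\rho(E))$.

Consider such a disk whose distance from $o$ lies in $(\delta_1,1/3)$. By (ii), its area with respect to $g$ is less than its area with respect to $\bar g$. Thus $\inf J_{1/2}<0$. Since $X_1\geq1$, we have $\inf J_1\geq0$. The infimum is continuous in $\mu$, so we may fix $\mu\in(1/2,1]$ with $\inf J_\mu=0$. Note that $X_\mu(1/2)>1$ and $\max|X_\mu'|<1$.

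By Lemma \ref{lem:reg}, the infimum is attained by a set $E$ whose relative boundary $\Sigma$ is a smooth, compact surface that avoids the plugs and is transverse to $\Gamma$. It is non-empty because $X_\mu(\pm1/2)>1$. We write
\[
t=t(E),\qquad X=X_\mu(t),\qquad s=\sqrt{1-X_\mu'(t)^2},\qquad Y=\frac{\length(\partial\Sigma)}{2\pi s}.
\]
Then $\area(\Sigma)=2\pi(1-X)$. By Lemma \ref{lem:variation} with $\lambda=X_\mu'(t)$ and by \eqref{eq:X}, the surface $\Sigma$ is minimal and
\begin{equation}\label{eq:stable}
Q(\phi)+\frac1{2\pi s^2X^3}\Big(\int_{\partial\Sigma}\phi\Big)^2\geq0\qquad\text{for all }\phi\in C^\infty(\Sigma).
\end{equation}

\emph{We claim that $\Sigma$ is connected and meets the region where $R>6$.} Let $\Sigma_j$ be a component of $\Sigma$. It separates $\hat N$. Let $E_j$ be a side with $t_j=t(E_j)\leq0$. The symmetric difference $E\triangle E_j$ is admissible, its relative boundary is $\Sigma\setminus\Sigma_j$, and $|t(E\triangle E_j)-t|\leq1/2-|t_j|$. Minimality of $E$ and convexity of $X_\mu$ give
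\[
\frac{\area(\Sigma_j)}{2\pi}\leq X_\mu(1/2)-X_\mu(|t_j|).
\]
In particular, $|t_j|<1/2$ and $\partial\Sigma_j\neq\emptyset$. Since $X_\mu'<X_{1/2}'$ on $(0,1/2]$, it follows that
\[
\area(\Sigma_j)<2\pi(1-\cos\rho(E_j)).
\]
Define $\rho_*\in(0,\pi/4)$ by $\sin^2\rho_*=0.18$. By Lemma \ref{lem:area} below, $\Sigma_j$ leaves $\{r\geq1/3\}$ and
\begin{equation}\label{eq:large}
\rho(E_j)>\rho_*,\qquad\area(\Sigma_j)\geq2\pi(1-\cos\rho_*).
\end{equation}
The isoperimetric inequality on $\Gamma$ gives $\length(\partial\Sigma_j)\geq2\pi\sin\rho(E_j)$. By the Gauss--Bonnet formula,
\[
\frac{Q(1_{\Sigma_j})}{2\pi}\leq1-3(1-\cos\rho_*)-2\sin\rho_*<0.
\]
If there were two components, a combination of their characteristic functions with zero boundary integral would violate \eqref{eq:stable}. The claim follows from (iii). From \eqref{eq:large} we also obtain
\begin{equation}\label{eq:range}
0.5\leq X^2\leq0.82.
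\end{equation}

\emph{Next, we show that $\Sigma$ is a disk.} Let $\zeta(r)=(\cos\frac13-\cos r)/\sin r$. Consider the Lipschitz vector field that equals $\zeta\nabla r$ on $\{r\geq1/3\}$ and vanishes elsewhere. We have $\zeta'+\zeta\cot r=1$ and $\zeta\cot r\leq1/2$, so its divergence along any plane is at most $1$. Moreover, $\zeta(\pi/4)=\sqrt2\cos\frac13-1>\frac13$. Since $\Sigma$ is minimal, $s\length(\partial\Sigma)\leq3\area(\Sigma)$. By \eqref{eq:X}, $s^2\geq X^{-2}-1$. Hence
\begin{equation}\label{eq:upper}
Y\leq\frac{3(1-X)}{s^2}\leq\frac{3X^2}{1+X}.
\end{equation}
If $\chi(\Sigma)\leq0$, then \eqref{eq:stable} with $\phi=1$ gives
\[
0\leq-3(1-X)-2Y+\frac{Y^2}{X^3}.
\]
The right-hand side is convex in $Y$ and negative at $Y=0$. At $Y=3X^2/(1+X)$, it equals $-3\big((1-X)^2+X^3\big)/(1+X)^2<0$. This contradicts \eqref{eq:upper}, so $\Sigma$ is a disk.

We now insert the components of the map from Lemma \ref{lem:hersch} into \eqref{eq:stable} and add. Since $|\Phi|=1$ and $R>6$ somewhere on $\Sigma$, we obtain the strict inequality
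\begin{equation}\label{eq:key}
0<3X-2c-2Y+\frac{c^2Y^2}{X^3}
\end{equation}
for $c\in(0,1)$. The test function $\phi=1$ gives the same inequality for $c=1$. If $Y^2\geq X^3$, we take $c=X^3/Y^2$ and find that $2Y+X^3/Y^2<3X$. This contradicts the inequality of arithmetic and geometric means. Thus $Y^2<X^3$.

\emph{To exclude this remaining case, we show that $Y^2\geq3/8$.} The isoperimetric inequality on $\Gamma$ gives $s^2Y^2\geq1/2-2t^2$. Let $k=\sqrt3/(4X)$. Since $s^2=1-t^2/(\mu X)^2$, it suffices to check that $t^2(1-k^2/\mu^2)\leq1/16$. Using $t^2=\mu(X^2-\mu)$, we compute
\[
t^2\Big(1-\frac{k^2}{\mu^2}\Big)=(X^2-\mu)\Big(\mu-\frac{k^2}{\mu}\Big)\leq2(X^2-\mu)(\mu-k)\leq\frac{(X^2-k)^2}{2}.
\]
The quantity $X^2-k$ increases with $X$ and lies in $(-0.12,0.35)$ in the range \eqref{eq:range}. As $0.35^2<1/8$, the assertion follows.

For $c=1$, the right-hand side of \eqref{eq:key} is convex in $Y$. It is non-positive at $Y=X^{3/2}$, as we have just seen. It is non-positive at $Y=\sqrt{3/8}$ provided that
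\[
X^3\big(2+\sqrt{3/2}-3X\big)\geq\frac38.
\]
The left-hand side is log-concave in the range \eqref{eq:range}. It exceeds $0.39$ at $X^2=0.5$ and $0.377$ at $X^2=0.82$, so this inequality holds. Therefore \eqref{eq:key} fails for $c=1$. This contradiction completes the proof. \qed

\begin{lemma}\label{lem:area}
Let $F\subset\hat N$ be a region whose relative boundary $S$ is a smooth, compact minimal surface transverse to $\Gamma$. Then
\[
\area(S)\geq2\pi\big(1-\cos\min\{\rho(F),\rho_*\}\big).
\]
If $S\subset\{r\geq1/3\}$, then $\area(S)\geq2\pi(1-\cos\rho(F))$.
\end{lemma}

\begin{proof}
We symmetrize. For $r\in[1/3,\pi/4]$, define $\psi(r)\in[0,\pi]$ so that $F$ occupies the solid angle $\omega(r)=2\pi(1-\cos\psi(r))$ in the sphere of radius $r$. In this shell, $\Delta_S\cos r=-2\cos r\neq0$, so the critical set of $r|_S$ has zero area. Apply the divergence theorem on $F$ to the divergence-free field $\nabla r/\sin^2r$. Together with the co-area formula, this shows that $\omega$ is absolutely continuous with
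\[
\sin^2r\,|\omega'|\leq\int_{S_r}\frac{|\langle\nu,\nabla r\rangle|}{|\nabla^Sr|}
\]
almost everywhere, where $S_r$ is the level set of $r|_S$ and $\nu$ is the normal of $S$. Also, $\length(S_r)\geq2\pi\sin r\sin\psi$ by the isoperimetric inequality. Hence
\[
\int_{S_r}\frac1{|\nabla^Sr|}\geq\sqrt{\length(S_r)^2+(\omega'\sin^2r)^2}\geq2\pi\sin r\sin\psi\sqrt{1+(\psi'\sin r)^2}.
\]
Consider the curve with polar coordinates $(r,\psi(r))$ in a unit $2$-sphere. Its distance $d$ from the great circle $\{\sin\psi=0\}$ satisfies $\sin d=\sin r\sin\psi$. Thus $\area(S)\geq2\pi\int\sin d$, where the integral is with respect to arclength.

At $r=\pi/4$, we have $d=\rho(F)$. Follow the curve inward until $d=0$ or $r=1/3$. Since $\rho_*<0.44<\pi/4-1/3$, this arc has length at least $\ell=\min\{\rho(F),\rho_*\}$. As $d$ is $1$-Lipschitz,
\[
\area(S)\geq2\pi\int_0^\ell\sin(\rho(F)-\sigma)\,d\sigma\geq2\pi(1-\cos\ell).
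\]
If $S\subset\{r\geq1/3\}$, then $\sin\psi(1/3)=0$. In this case the arc ends at $d=0$, and we may take $\ell=\rho(F)$.
\end{proof}

\section{Proof of Theorem \ref{thm:spin}}

Since $\partial\Omega$ is simply connected, $M\cup(\Sp^n\setminus\Omega)$ is spin. By Lemma \ref{lem:reduction}, it suffices to rule out a spin strict filling $(N,g)$ of radius $\arctan(3\sqrt\kappa)-\arctan\sqrt\kappa$ when $\kappa=\kappa(n)>0$ is small. After scaling, we have $R\geq4\kappa n(n-1)$, with strict inequality somewhere, and there are stereographic coordinates in which
\[
g=(1+\kappa|x|^2)^{-2}dx^2\quad\text{on }\R^n\setminus B,\qquad B=\{|x-2e_1|\leq1\}.
\]
Let $p,q\in N$ be the points $x=\infty$ and $x=0$. We write $\omega$ for the area of $\Sp^{n-1}$ and $C$ for constants that depend only on $n$.

Let $G_p$ and $G_q$ be the positive Green's functions of $-\Delta+n(n-2)\kappa$ with poles at $p$ and $q$. The metrics
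\[
h=G_p^{4/(n-2)}g,\qquad h^*=G_q^{4/(n-2)}g
\]
have non-negative scalar curvature, positive somewhere. Let $x^*=x/|x|^2$. Outside $B$, we have $h=U^{4/(n-2)}dx^2$ and $h^*=(U^*)^{4/(n-2)}(dx^*)^2$, where $U(x)$ and $U^*(x^*)$ are harmonic. We normalize $G_p$ and $G_q$ so that both functions tend to $1$ at infinity, and we write
\[
U=1+m|x|^{2-n}+O(|x|^{1-n}).
\]
By Lemma \ref{lem:spinor} (a) below, $m>0$. The function $G_p=U(1+\kappa|x|^2)^{(n-2)/2}$ is subharmonic for $g$, so its flux through $\{|x|=4\}$ is non-negative. This says that
\begin{equation}\label{eq:msmall}
m\leq4^n\kappa.
\end{equation}
The quotient $G_q/G_p$ is $h$-harmonic and equals $|x|^{2-n}U^*/U$ outside $B$. Comparing its fluxes at $p$ and $q$, we see that $U(0)=U^*(0)$. Call this number $\lambda$. By the maximum principle, \eqref{eq:msmall}, and Harnack's inequality, $1/2\leq\lambda\leq C$. Thus Lemma \ref{lem:spinor} applies to $h$ and $h^*$ with uniform constants. Let $\Psi,f$ and $\Psi^*,f^*$ be the objects it provides.

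From now on, derivatives and integrals refer to $h$. Let
\[
u=\frac{G_q}{\lambda G_p},\qquad s=u^{-1/(n-2)},\qquad\varepsilon=f(q).
\]
Then $s$ is asymptotic to the distance from $q$ near $q$ and to $|x|$ near infinity. For every regular value $r$,
\begin{equation}\label{eq:flux}
\int_{\{s=r\}}|\nabla s|=\omega r^{n-1}.
\end{equation}
We have $u\leq C|x|^{2-n}$ on $\{|x|\leq1/2\}$, and $u\leq C$ elsewhere by the maximum principle. Green's formula and Lemma \ref{lem:spinor} (a), (b) give
\begin{equation}\label{eq:eps}
\varepsilon=\frac1{(n-2)\omega}\int u\,(-\Delta f)\leq Cm.
\end{equation}

\emph{We first bound the areas of the level sets of $s$ from below.} (In dimension $3$, compare the work of O.~Munteanu and J.~Wang \cite{MW}.) By conformal covariance, $s^{1-n}\Psi^*\tau$ is an $h$-harmonic spinor away from $q$ for every constant spinor $\tau$. Hence
\[
r^{1-n}\int_{\{s=r\}}\langle\nu\cdot\Psi^*\tau,\Psi\sigma\rangle
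\]
does not depend on $r$. Up to a constant unitary map, the spin frames of $x$ and $x^*$ differ by Clifford multiplication with $x/|x|$. Letting $r\to0$ and $r\to\infty$, we find that this quantity equals both $\omega\langle\tau',\Psi(q)\sigma\rangle$ and $\omega\langle\Psi^*(p)\tau,\sigma'\rangle$, where $\tau\mapsto\tau'$ and $\sigma\mapsto\sigma'$ are unitary. It follows that $f^*(p)=f(q)=\varepsilon$. Choose unit spinors with $|\langle\tau',\Psi(q)\sigma\rangle|^2\geq1-\varepsilon$. Since $|\Psi\sigma|\leq1$ and $|\Psi^*\tau|\leq1$, we conclude that
\begin{equation}\label{eq:levelarea}
\area\{s=r\}\geq\sqrt{1-\varepsilon}\;\omega r^{n-1}.
\end{equation}

\emph{Next, we turn this bound into a monotonicity formula.} The equation for $G_p$ shows that $y=G_p^{2/(n-2)}$ satisfies
\begin{equation}\label{eq:y}
\Delta(y^2)=(n+2)|\nabla y|^2+4n\kappa.
\end{equation}
Let $Z(r)=(\omega r^{n-1})^{-1}\int_{\{s=r\}}y^2|\nabla s|$. Since $s^{1-n}\nabla s$ is divergence-free,
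\begin{equation}\label{eq:Z}
\omega r^{n-1}Z'(r)=\int_{\{s=r\}}\partial_\nu(y^2)=\int_{\{s<r\}}\Delta(y^2).
\end{equation}
The critical set of $u$ has measure zero by unique continuation. Thus $Z$ extends to a $C^1$ function on $(0,\infty)$ with locally absolutely continuous derivative. By \eqref{eq:flux}, \eqref{eq:levelarea}, and the Cauchy--Schwarz inequality,
\[
\int_{\{s=r\}}\frac1{|\nabla s|}\geq(1-\varepsilon)\,\omega r^{n-1},\qquad\int_{\{s=r\}}\frac{|\nabla y|^2}{|\nabla s|}\geq\omega r^{n-1}\frac{(Z')^2}{4Z}.
\]
We differentiate \eqref{eq:Z} using the co-area formula and \eqref{eq:y}. In terms of
\[
\eta=\sqrt Z,\qquad T=\frac{2\eta\eta'}{r}-(\eta')^2-4\kappa(1-\varepsilon),
\]
the result is $\eta(\eta''-\eta'/r)+\frac n2T\geq0$. Therefore
\begin{equation}\label{eq:mono}
\Big(\frac{r^n}{\eta^n}\,T\Big)'=2\,\frac{r^n}{\eta^n}\Big(\frac1r-\frac{\eta'}{\eta}\Big)\Big(\eta\Big(\eta''-\frac{\eta'}r\Big)+\frac n2T\Big)\geq0\qquad\text{where }\eta'<\frac\eta r.
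\end{equation}
Note also that $\eta$ is increasing, so that $\eta\geq y(q)\geq1/4$.

\emph{We now evaluate $T$ in the round region.} Fix $L\geq6$ and take $\kappa$ small in terms of $n$ and $L$. The constants in $O_L$ may depend on $L$; those in $O$ do not. By \eqref{eq:msmall}, \eqref{eq:eps}, and Lemma \ref{lem:spinor} (c), we have $|\partial U|\leq C\sqrt m$ on $\{|x|=4\}$ and $|\partial U^*|\leq C\sqrt m$ on $\{|x^*|\leq1/4\}$. Expansion in spherical harmonics gives, for $|x|\geq5$,
\[
U=1+m|x|^{2-n}+O(\sqrt m\,|x|^{1-n}),\qquad U^*/\lambda=1+O(\sqrt m\,|x|^{-1}).
\]
Both remainders may be differentiated, and \emph{both have mean zero on each sphere} $\{|x|=\text{const}\}$. Recall that $s=|x|(\lambda U/U^*)^{1/(n-2)}$ and $y=(1+\kappa|x|^2)U^{2/(n-2)}$ here. By the maximum principle, $s<L$ on the compact region bounded by $\{|x|=5\}$. Thus $\{s=L\}$ is a radial graph $|x|=L+\xi$, where $\xi=O_L(\sqrt m)$ in $C^1$ and the mean of $\xi$ is $O_L(m)$.

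Let $b=1+\kappa L^2$. On this graph, $y^2-b^2$ is $O_L(\sqrt m)$ and has angular mean $O_L(m)$. The probability measure that defines $Z(L)$ has density $1+O_L(\sqrt m)$ with respect to normalized angular measure. Hence
\begin{equation}\label{eq:ZL}
Z(L)=b^2+O_L(m).
\end{equation}
With $W=U^{2n/(n-2)}$, the flux of $\nabla(y^2)$ through $\{|x|=L\}$ is the Euclidean integral of
\[
4\kappa Lb\,W+\frac2n\,b^2\,\partial_{|x|}W.
\]
The mean of $W$ is $1+O_L(m)$. The mean of $\partial_{|x|}W$ is $-2nmL^{1-n}+O(mL^{1-2n})+O_L(m^{3/2})$. Between this sphere and $\{s=L\}$, equation \eqref{eq:y} gives
\[
\Delta(y^2)=4n\kappa+4(n+2)\kappa^2L^2+O_L(\kappa\sqrt m+m).
\]
This region has volume $O_L(\sqrt m)$ and signed volume $O_L(m)$, so it contributes $O_L(\kappa m+m^{3/2})$ to \eqref{eq:Z}. Using \eqref{eq:msmall}, we arrive at
\[
\frac{Z'(L)}L=4\kappa b-4mL^{-n}+O(mL^{-2n})+O_L(\sqrt\kappa\,m).
\]
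Since $T=Z'/r-(Z')^2/(4Z)-4\kappa(1-\varepsilon)$, it follows from \eqref{eq:eps} and \eqref{eq:ZL} that
\[
T(L)=m\big(-4L^{-n}+O(L^{-2n})+O_L(\sqrt\kappa)\big).
\]
We choose $L=L(n)$ large and then $\kappa=\kappa(n)$ small, so that $T(L)<0$.

On the other hand, $\eta'(L)=O_L(\kappa)$ is less than $\eta(L)/L$. Let $(r_1,L]$ be the maximal interval on which $\eta'<\eta/r$. On this interval, $T\geq-4\kappa$. If $r_1>0$, then $T(r_1)\geq\eta(r_1)^2/r_1^2-4\kappa>0$. Whether or not $r_1=0$, we have $\liminf_{r\searrow r_1}(r/\eta)^nT\geq0$. By \eqref{eq:mono}, $T(L)\geq0$. This contradiction completes the proof. \qed

\medskip

It remains to prove the spinor estimates. Part (a) is the argument of E.~Witten \cite{Witten}. Parts (b) and (c) are in the spirit of the curvature estimates of H.~Bray and F.~Finster \cite{BF}.

\begin{lemma}\label{lem:spinor}
Let $B\subset\R^n$ be a closed ball with $0\notin B$, and let $K\subset\R^n\setminus B$ be compact. Consider a complete, connected spin manifold with $R\geq0$ that is isometric, outside a compact set, to $(\R^n\setminus B,U^{4/(n-2)}dx^2)$, where $U=1+m|x|^{2-n}+O(|x|^{1-n})$ is positive and harmonic. For a constant spinor $\sigma$, let $\Psi\sigma$ be the harmonic spinor asymptotic to $\sigma$. Let $|\Psi|^2$ and $|\nabla\Psi|^2$ denote averages over an orthonormal basis of constant spinors, and let $f=1-|\Psi|^2$. There is a constant $C$, depending only on $n$, $B$, $K$, and an upper bound for $U(0)$, such that the following hold:
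\begin{enumerate}[(a)]
\item $|\Psi\sigma|\leq|\sigma|$, $\;-\Delta f=2|\nabla\Psi|^2+\frac12R|\Psi|^2$, and $\int(-\Delta f)=2(n-1)\omega m$. If $R\not\equiv0$, then $m>0$.
\item $|\nabla\Psi|^2\leq Cm$ on $K$.
\item If $f(0)\leq1/C$, then $|\partial U|^2\leq Cf(0)$ on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the existence and uniqueness of $\Psi\sigma$, see \cite{Witten,Bartnik}. The Lichnerowicz formula gives the equation for $f$ and shows that $|\Psi\sigma|^2$ is subharmonic. Thus $|\Psi\sigma|\leq|\sigma|$. Outside $B$, the spinor $U^{(n-1)/(n-2)}\Psi\sigma$ solves the Euclidean Dirac equation, so it equals $\sigma+O(|x|^{1-n})$. Hence $f=\frac{2(n-1)}{n-2}m|x|^{2-n}+O(|x|^{1-n})$, and the divergence theorem gives the integral identity. If $m=0$, then $f=0$ and $R=0$. This proves (a).

Let $D$ be the exterior of a ball that is concentric with $B$ and slightly larger, with $K\cup\{0\}\subset D$. On $D$, and on any other such exterior, the maximum principle and Harnack's inequality bound $U$ uniformly from above and below. Moreover, $U$ and $U^{(n-1)/(n-2)}\Psi\sigma$ are bounded Euclidean harmonic functions. They therefore approach their limits at the uniform rate $C|x|^{2-n}$, with corresponding bounds for all derivatives.

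Outside $B$, the metric is conformally flat and scalar flat. Thus its curvature tensor $\mathrm{Rm}$ is divergence-free, and $\nabla^*\nabla\Psi=0$. Commuting derivatives, we see that $\nabla\Psi$ solves a homogeneous linear system $\nabla^*\nabla(\nabla\Psi)=\mathrm{Rm}*\nabla\Psi$. For $x\in D$ and $\varrho$ a small fixed multiple of $1+|x|$, interior estimates give
\begin{equation}\label{eq:interior}
|\nabla\Psi|^2(x)+\varrho^2|\nabla^2\Psi|^2(x)\leq C\varrho^{-n}\int_{B_\varrho(x)}|\nabla\Psi|^2.
\end{equation}
Together with (a), this proves (b).

The function $Uf$ is non-negative and Euclidean superharmonic on $\R^n\setminus B$. Comparison with the Dirichlet Green's function of this domain with pole at $0$ gives $\varrho^{2-n}\int_{B_\varrho(x)}|\nabla\Psi|^2\leq Cf(0)$. The weak Harnack inequality bounds the integral of $f$ over each compact subset by a multiple of $f(0)$. In view of the uniform derivative and decay bounds, $f\leq1/2$ on $D$ when $f(0)$ is small. The spinorial Ricci identity gives $|\Ric|\,|\Psi|\leq C|\nabla^2\Psi|$. By \eqref{eq:interior},
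\[
|\Ric|\leq C\sqrt{f(0)}\,(1+|x|)^{-2}\qquad\text{on }D.
\]
The formula for the Ricci tensor of a conformally flat metric shows that $|\partial^2U|\leq C(|\partial U|^2+|\Ric|)$. We also know that $|\partial U|\leq C(1+|x|)^{1-n}$, which is integrable along rays. Gronwall's inequality, applied from infinity along rays from the center of $B$, now gives (c).
\end{proof}

\begin{remark}
We have not optimized the radius $1/3$, and the local results of \cite{BM,CMT} apply to larger balls. The proofs here do not determine the largest radius for which rigidity holds, nor whether the spin assumption in Theorem \ref{thm:spin} is needed when $n\geq4$.
\end{remark}

\appendix

\section{Existence and regularity of minimizers}\label{sec:reg}

We use the notation of Section 3. The boundary term in $J_\mu$ is not linear, so the regularity theory for capillary surfaces does not apply directly. We reduce to the following result of G.~De Philippis and F.~Maggi \cite{DPM1,DPM2}, which extends work of J.~Taylor \cite{Taylor}. Let $|\lambda|<1$ and $\mathcal L=P+\lambda a$. Suppose that
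\begin{equation}\label{eq:almost}
\mathcal L(E)\leq\mathcal L(F)+\Lambda\vol(E\triangle F)
\end{equation}
for some $\Lambda>0$ and all $F$ that differ from $E$ only near $\Gamma$. Then, in dimension $3$, the closure of the relative boundary of $E$ is a $C^{1,\alpha}$ surface with boundary near $\Gamma$ and meets $\Gamma$ at the angle given by Young's law.

\begin{lemma}\label{lem:reg}
Let $\mu\in(1/2,1]$. Then $J_\mu$ has an admissible minimizer $E$. Its relative boundary is a smooth, compact surface that avoids the plugs and is transverse to $\Gamma$.
\end{lemma}

\begin{proof}
Let $\ell=\max|X_\mu'|<1$. For a set $F$ and small $\sigma>0$, let $p_F(\sigma)$ be its perimeter within distance $\sigma$ of $\Gamma$. Let $F_\sigma\subset\Gamma$ be the radial projection of its slice at depth $\sigma$, and let $F_0$ be its trace. For almost every $\sigma$,
\begin{equation}\label{eq:trace}
\area(F_\sigma\triangle F_0)\leq(1+C\sigma)\,p_F(\sigma).
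\end{equation}
This gives the usual lower semi-continuity of $P+\lambda a$ for $|\lambda|\leq\ell$. Since $X_\mu$ is a supremum of affine functions with such slopes, $J_\mu$ is lower semi-continuous. The direct method gives a minimizer $E$.

Consider a plug. Replacing $E$ by its complement if necessary, we may assume that the plug is disjoint from $E$. The distance $d$ from the plug satisfies $\Delta d<0$ on a collar $\{0<d<d_0\}$. If $E$ met this collar in positive volume, the divergence theorem for $\nabla d$ would show that removing $E\cap\{d<d_1\}$ lowers the perimeter for a suitable $d_1<d_0$. Thus the boundary of $E$ avoids the plugs. Away from $\Gamma$ it is locally area-minimizing, and hence smooth.

Next, pull $E$ back by a radial $(1+C\sigma)$-bi-Lipschitz map from $\hat N$ onto the set of points of depth at least $\sigma$. The new set has trace $E_\sigma$ and perimeter at most $P(E)-p_E(\sigma)+C\sigma$. Minimality and \eqref{eq:trace} give $p_E(\sigma)\leq C\sigma+\ell(1+C\sigma)p_E(\sigma)$. Hence $p_E(\sigma)\leq C\sigma$ for small $\sigma$.

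Let $\lambda=X_\mu'(t(E))$, and let $F$ be an admissible minimizer of $\mathcal L(F)+\Lambda\vol(E\triangle F)$. Put $v=\vol(E\triangle F)$ and $\beta=\area(E_0\triangle F_0)$. The constants below do not depend on $\Lambda$. Since $J_\mu(F)\geq J_\mu(E)$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Lambda v\leq\mathcal L(E)-\mathcal L(F)\leq C\beta^2.
\end{equation}
Given a small $\sigma$, choose $\sigma'\in(\sigma,2\sigma)$ with $\area(E_{\sigma'}\triangle F_{\sigma'})\leq Cv/\sigma$. Compare $F$ with the set that agrees with $E$ up to depth $\sigma'$ and with $F$ elsewhere. This gives the first of the following inequalities, and \eqref{eq:trace} gives the second:
\[
p_F(\sigma')\leq p_E(\sigma')+\frac{Cv}\sigma+\ell\beta,\qquad\beta\leq(1+C\sigma)\big(p_E(\sigma')+p_F(\sigma')\big)+\frac{Cv}\sigma.
\]
Since $\ell<1$, we obtain $\beta\leq C(\sigma+v/\sigma)$ for all small $\sigma$. By \eqref{eq:taylor}, $v$ is small when $\Lambda$ is large. If $v>0$, the choice $\sigma=\sqrt v$ gives $\beta^2\leq Cv$, which contradicts \eqref{eq:taylor} for large $\Lambda$. Thus $F=E$, and \eqref{eq:almost} holds.

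The relative boundary of $E$ is therefore $C^{1,\alpha}$ up to $\Gamma$. It is minimal and has constant contact angle in $(0,\pi)$, so it is smooth by Schauder theory.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} M.~Anderson and L.~Rodr\'iguez, \emph{Minimal surfaces and $3$-manifolds of nonnegative Ricci curvature}, Math. Ann. \textbf{284} (1989).

\bibitem{Bartnik} R.~Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. \textbf{39} (1986).

\bibitem{Bray} H.~Bray, \emph{The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature}, Ph.D. thesis, Stanford University, 1997.

\bibitem{BF} H.~Bray and F.~Finster, \emph{Curvature estimates and the positive mass theorem}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem{BM} S.~Brendle and F.~Marques, \emph{Scalar curvature rigidity of geodesic balls in $S^n$}, J. Differential Geom. \textbf{88} (2011).

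\bibitem{BMN} S.~Brendle, F.~Marques, and A.~Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. \textbf{185} (2011).

\bibitem{CCE} A.~Carlotto, O.~Chodosh, and M.~Eichmair, \emph{Effective versions of the positive mass theorem}, Invent. Math. \textbf{206} (2016).

\bibitem{CEM} O.~Chodosh, M.~Eichmair, and V.~Moraru, \emph{A splitting theorem for scalar curvature}, Comm. Pure Appl. Math. \textbf{72} (2019).

\bibitem{CY} D.~Christodoulou and S.-T.~Yau, \emph{Some remarks on the quasi-local mass}, Contemp. Math. \textbf{71} (1988).

\bibitem{Corvino} J.~Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000).

\bibitem{CMT} G.~Cox, P.~Miao, and L.-F.~Tam, \emph{Remarks on a scalar curvature rigidity theorem of Brendle and Marques}, Asian J. Math. \textbf{17} (2013).

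\bibitem{DPM1} G.~De Philippis and F.~Maggi, \emph{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law}, Arch. Ration. Mech. Anal. \textbf{216} (2015).

\bibitem{DPM2} G.~De Philippis and F.~Maggi, \emph{Dimensional estimates for singular sets in geometric variational problems with free boundaries}, J. Reine Angew. Math. \textbf{725} (2017).

\bibitem{DK} D.~DeTurck and J.~Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981).

\bibitem{Eichmair} M.~Eichmair, \emph{The size of isoperimetric surfaces in $3$-manifolds and a rigidity result for the upper hemisphere}, Proc. Amer. Math. Soc. \textbf{137} (2009).

\bibitem{HW1} F.~Hang and X.~Wang, \emph{Rigidity and non-rigidity results on the sphere}, Comm. Anal. Geom. \textbf{14} (2006).

\bibitem{HW2} F.~Hang and X.~Wang, \emph{Rigidity theorems for compact manifolds with boundary and positive Ricci curvature}, J. Geom. Anal. \textbf{19} (2009).

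\bibitem{Hersch} J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris \textbf{270} (1970).

\bibitem{HI} G.~Huisken and T.~Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001).

\bibitem{Li} C.~Li, \emph{A polyhedron comparison theorem for $3$-manifolds with positive scalar curvature}, Invent. Math. \textbf{219} (2020).

\bibitem{Liu} G.~Liu, \emph{$3$-manifolds with nonnegative Ricci curvature}, Invent. Math. \textbf{193} (2013).

\bibitem{Llarull} M.~Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. \textbf{310} (1998).

\bibitem{MN} F.~Marques and A.~Neves, \emph{Rigidity of min-max minimal spheres in three-manifolds}, Duke Math. J. \textbf{161} (2012).

\bibitem{Miao} P.~Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. \textbf{6} (2002).

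\bibitem{MT} P.~Miao and L.-F.~Tam, \emph{On the volume functional of compact manifolds with boundary with constant scalar curvature}, Calc. Var. Partial Differential Equations \textbf{36} (2009).

\bibitem{MW} O.~Munteanu and J.~Wang, \emph{Comparison theorems for 3D manifolds with scalar curvature bound}, Int. Math. Res. Not. (2023).

\bibitem{RS} A.~Ros and R.~Souam, \emph{On stability of capillary surfaces in a ball}, Pacific J. Math. \textbf{178} (1997).

\bibitem{Shen} Y.~Shen, \emph{A note on Fischer--Marsden's conjecture}, Proc. Amer. Math. Soc. \textbf{125} (1997).

\bibitem{ST} Y.~Shi and L.-F.~Tam, \emph{Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. \textbf{62} (2002).

\bibitem{Taylor} J.~Taylor, \emph{Boundary regularity for solutions to various capillarity and free boundary problems}, Comm. Partial Differential Equations \textbf{2} (1977).

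\bibitem{Weinstock} R.~Weinstock, \emph{Inequalities for a classical eigenvalue problem}, J. Rational Mech. Anal. \textbf{3} (1954).

\bibitem{Witten} E.~Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981).

\end{thebibliography}

\end{document}
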